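\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{pb}[dfn]{Problem}
\newtheorem{rmq}[dfn]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}

\title{Analytic quantization of holomorphic Poisson structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every holomorphic Poisson manifold is quantized by an algebroid stack of analytic symbols, that is, of series in $\hbar$ whose $n$-th coefficient grows at most like $C^nn!$. This extends to arbitrary Poisson structures the existence theorem of Polesello and Schapira for complex symplectic manifolds. On Stein manifolds and on real analytic manifolds we obtain a global star-product with the same growth, and we show that this growth is optimal. We also treat Jacobi manifolds.

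The first section collects what we need about analytic symbols and Kontsevich's graphs.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper shows that deformation quantization of holomorphic Poisson manifolds can be carried out, globally, with analytic symbols in place of formal power series.

An analytic symbol is a series $\sum\hbar^nf_n$ of holomorphic functions such that locally $|f_n|\le C^{n+1}n!$. These are the symbols of analytic microlocal analysis \cite{BK,SKK,Sj}. Their Borel transforms converge near the origin, and they can be evaluated at small values of $\hbar$ with an error $O(e^{-c/|\hbar|})$.

Global quantizations in this class have been constructed in non-degenerate situations. Kashiwara \cite{Ka} treated complex contact manifolds, and Polesello and Schapira \cite{PS} complex symplectic ones. Both constructions rest on the Darboux theorem and on quantized contact transformations. For real analytic K\"ahler manifolds there is an analytic Berezin--Toeplitz calculus \cite{RSV,De,Ch}.

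An arbitrary Poisson structure has no local normal form, and the global results available for it are formal. They are due to Kontsevich \cite{K1,K2}, Yekutieli \cite{Ye}, and Calaque and Halbout \cite{CH}, and they are the setting of the theory of modules of \cite{KS}. Convergence results for Kontsevich's formula are known for linear Poisson structures \cite{ADS} and for its tree part \cite{CDF}; see \cite{Wa} for a survey of the convergence problem. To our knowledge it has remained open whether a general holomorphic Poisson manifold can be quantized with analytic symbols.

We prove that it can (Theorem \ref{thm-main}). When the manifold has a holomorphic connection, for instance when it is Stein, the resulting stack comes from a global star-product (Theorem \ref{thm-actual}). The same then holds for every real analytic Poisson manifold. We also give a version for complex Jacobi manifolds (Theorem \ref{thm-jacobi}), and show that the factor $n!$ cannot be lowered (Proposition \ref{prop-sharp}). \\

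The guiding idea is that of \cite{CH}. Formality turns a Poisson structure into a datum with three layers: products, gauge transformations, and functions of degree $-1$. If the third layer is kept, the local quantizations always glue to a stack. In \cite{CH} this datum is obtained from a chain of quasi-isomorphisms \cite{CVdB}, which gives no information on growth. We use its infinitesimal form, a family of products with a connection and a curvature, as in Cattaneo--Felder--Tomassini \cite{CFT}, and we integrate it by Fedosov's iteration \cite{Fe}. Similar twisted connections are used for formal deformations of gerbes in \cite{BGNT}.

The difficulty is that the connection contains terms like $\hbar\pa^2$. Iterating such a term leads out of the analytic class, since $\sum\hbar^n\pa^{2n}f$ grows like $(2n)!$. We show that at every order in $\hbar$ exactly one derivative is in excess, and that integration along the parameters recovers it. The estimates combine Nagumo's norms \cite{Na} with weights modelled on those of \cite{BK}. The bound on Kontsevich's integrals by a count of preimages follows an idea of \cite{ADS}.

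We do not classify analytic quantizations, and we say nothing about Borel summability.

All manifolds are paracompact. The letter $C$ denotes a constant independent of the order in $\hbar$, whose value may change from line to line. \\

The paper is organized as follows. Section 1 introduces analytic symbols and operators, and bounds the coefficients of Kontsevich's morphism.

Section 2 attaches a curved connection to a family of charts and proves a non-linear Poincar\'e lemma for it in the analytic class.

Section 3 states the quantization problems and solves them, first by stacks and then by star-products. It ends with the homogeneous case and with optimality.

\section{Preliminaries}

\subsection{Analytic symbols and analytic operators}

\subsubsection{Symbols}

Let $X$ be a complex manifold of dimension $d$. A series $f=\sum_{n\ge0}\hbar^nf_n\in\cO_X[[\hbar]]$ is an \emph{analytic symbol} if every point has a neighbourhood on which $|f_n|\le C^{n+1}n!$ for some $C$ and all $n$. These series form a sheaf $\cG_X$. We write $\mathbf k$ for the ring of constant analytic symbols. Analytic series of sections of a vector bundle are defined in the same way.

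An \emph{analytic formal Poisson structure} is an analytic series of bivector fields $\pi_\hbar=\sum_{l\ge1}\hbar^l\pi_l$ with $[\pi_\hbar,\pi_\hbar]=0$. The main example is $\hbar\pi$, for a holomorphic Poisson structure $\pi$.

\subsubsection{Operators}

Let $S$ be a complex manifold of parameters and let $W\subset S\times X$ be open. We write points as $(s,y)$. All polydifferential operators on $W$ have holomorphic coefficients and differentiate in $y$ only. In coordinates we use the maximum norm $|y|$.

\begin{dfn}\label{dfn-op}
A series $P=\sum\hbar^nP_n$ of $m$-differential operators
$$
P_n=\sum p^n_{\alpha_1\dots\alpha_m}\,\pa^{\alpha_1}\otimes\dots\otimes\pa^{\alpha_m}
$$
is \emph{analytic of excess $j$} if $P_n$ has order at most $n+j$ in each argument and if, locally on $W$,
\begin{equation}\label{eq-coeff}
|p^n_{\alpha_1\dots\alpha_m}|\le \frac{C^{n+1}\,n!}{\alpha_1!\cdots\alpha_m!}\,.
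\end{equation}
\end{dfn}

There are at most $(d+1)^q$ multi-indices of length $\le q$. So, by Cauchy's inequalities, the order condition and \eqref{eq-coeff} imply that for every small $\delta>0$ one has locally
\begin{equation}\label{eq-sup}
|P_n(f_1,\dots,f_m)(s,y)|\le C^{n+1}n!\,\prod_i\ \sup_{|y'-y|<\delta}|f_i(s,y')|\,.
\end{equation}
Conversely \eqref{eq-sup} for one value of $\delta$, applied to the monomials $(y'-y)^{\alpha_i}$, gives \eqref{eq-coeff}. Hence the definition is invariant under changes of coordinates on $X$, including those that depend on $s$.

A \emph{star-product} is an associative product $\sum\hbar^nB_n$ on $\cO_X[[\hbar]]$ with unit $1$, where $B_0$ is the usual product and each $B_n$ is bidifferential. It \emph{quantizes} $\pi$ if $B_1(f,g)-B_1(g,f)=\pi(df,dg)$. We call it \emph{analytic} if it is analytic of excess $0$. The order condition is the one called naturality in \cite{GR}.

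\subsection{Kontsevich's morphism}

\subsubsection{The formula}

We recall from \cite[\S6 and \S7]{K1} the $L_\infty$-morphism $(\cU_n)_{n\ge1}$ from polyvector fields to polydifferential operators on affine space. It is given by universal formulas with real coefficients, so it applies to holomorphic fields on open subsets of $\C^d$.

Let $\gamma_i$ be a $k_i$-vector field for $1\le i\le n$. Put $E=\sum k_i$ and $m=E-2n+2$. Then $\cU_n(\gamma_1,\dots,\gamma_n)$ is zero if $m<0$, and otherwise it is the $m$-differential operator $\sum_\Gamma w_\Gamma\,\cU_\Gamma(\gamma_1,\dots,\gamma_n)$. The sum runs over directed graphs with $n$ aerial and $m$ ground vertices. The $i$-th aerial vertex has $k_i$ ordered outgoing edges, ground vertices have none, and there are no loops and no parallel edges.

To compute $\cU_\Gamma$ one labels the edges by indices in $\{1,\dots,d\}$. At the $i$-th aerial vertex one places the component of $\gamma_i$ given by the outgoing labels, and at the ground vertices one places the arguments. One differentiates each of these functions according to its incoming labels, multiplies, and sums over the labellings.

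Up to sign and to the factor $\prod 1/k_i!$, the weight is
$$
w_\Gamma=\frac1{(2\pi)^E}\int_{C_{n,m}}\bigwedge_ed\varphi_e\,,\qquad
\varphi_{p\to q}=\arg\frac{q-p}{q-\bar p}\,.
$$
Here $C_{n,m}$ is the space of configurations of $n$ points in the upper half-plane and $m$ ordered points on $\R$, modulo the maps $p\mapsto ap+b$. Its dimension is $E$.

The map $\cU_1$ is the Hochschild--Kostant--Rosenberg map, normalized so that $\cU_1(\xi)=\xi$ for a vector field and $\cU_1(\pi)(f,g)=\frac12\pi(df,dg)$. We use the following properties.
\begin{itemize}
\item[(K1)] The $\cU_n$ commute with affine transformations, and their values vanish on constants in each argument.
\item[(K2)] For $n\ge2$, $\cU_n$ vanishes if all its arguments are vector fields.
\item[(K3)] For $n\ge2$, $\cU_n$ vanishes if one argument is an affine vector field.
\end{itemize}
In \cite{K1} the last property is stated for linear fields. Their translates span the affine fields, so (K1) gives the form above.

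\subsubsection{Size of the coefficients}

\begin{lem}\label{lem-weight}
One has $|w_\Gamma|\le2^E$.
\end{lem}
\begin{proof}
Fix the first aerial point at $\sqrt{-1}$. Then $C_{n,m}$ is an open subset of $\R^E$. Consider the map $\varphi=(\varphi_e)_e$ to the torus $(\R/2\pi\mathbb Z)^E$. By the area formula, $|w_\Gamma|$ is at most the largest number of regular points of $\varphi$ in a fibre.

The angle $\varphi_{p\to q}$ is the argument of the non-zero number $(q-p)(\bar q-p)$. On the fibre over $(\vartheta_e)_e$ the $E$ polynomials
$$
\mathrm{Im}\big(e^{-\sqrt{-1}\,\vartheta_e}(q-p)(\bar q-p)\big)=|(q-p)(\bar q-p)|\,\sin(\varphi_e-\vartheta_e)
$$
therefore vanish. They have degree at most $2$, and at a regular point of $\varphi$ their differentials are independent. B\'ezout's theorem leaves room for at most $2^E$ such points.
\end{proof}

\begin{lem}\label{lem-graph}
Let $\gamma_1,\dots,\gamma_n$ be vector or bivector fields. Assume that the components of $\gamma_i$ are bounded by $M_i$ on the polydisc of radius $\delta\le1$ centred at $z$. Then $\cU_n(\gamma_1,\dots,\gamma_n)$ has order at most $n$ in each argument. Its coefficient of $\pa^{\alpha_1}\otimes\dots\otimes\pa^{\alpha_m}$ at $z$ is at most
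$$
C^n\,E!\,\frac{M_1\cdots M_n}{\alpha_1!\cdots\alpha_m!}
$$
in absolute value, where $C$ depends only on $d$ and $\delta$.
\end{lem}
\begin{proof}
There are no parallel edges, so a ground vertex receives at most $n$ edges. This is the bound on the order.

A labelled graph is determined by giving each of the $E$ edges a target and an index. So at most $E!/(\prod\mu_i!\prod\alpha_j!)$ labelled graphs apply prescribed derivatives $\pa^{\mu_i}$ at the aerial vertices and $\pa^{\alpha_j}$ at the ground vertices. By Cauchy's inequalities and Lemma \ref{lem-weight}, each of them contributes at most $2^E\prod\mu_i!\,\delta^{-|\mu_i|}M_i$. There are at most $2^{E+nd}$ families $(\mu_1,\dots,\mu_n)$ of total length $\le E$, and $E\le2n$.
\end{proof}

\section{Families of charts and curved connections}

From now on $\pi_\hbar$ is an analytic formal Poisson structure on $X$.

\subsection{The triple attached to a family of charts}

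A \emph{family of charts} on an open set $W\subset S\times X$ is a holomorphic map $z:W\to\C^d$ such that $(s,y)\mapsto(s,z(s,y))$ is a local isomorphism. Let $\cE^p$ be the sheaf of formal series in $\hbar$ of holomorphic $p$-forms on $W$ that involve only the differentials of the parameters. Let $\dd$ be the de Rham differential in $s$, with $y$ fixed.

In the coordinates $(s,z)$ we have $\dd=\dd^z+\xi$, where $\dd^z$ is the differential in $s$ with $z$ fixed and $\xi=\sum(\dd z^i)\,\pa/\pa z^i$. Since $\dd^2=0$ and $\pi_\hbar$ does not depend on $s$, the sum $\xi+\pi_\hbar$ is a Maurer--Cartan element for $\dd^z$ and the Schouten bracket. Extend $\cU$ linearly over forms on $S$ and put
\begin{align*}
\star&=B_0+\sum_{n\ge1}\frac1{n!}\,\cU_n(\pi_\hbar,\dots,\pi_\hbar)\,,\\
A&=\sum_{n\ge1}\frac1{n!}\,\cU_{n+1}(\xi,\pi_\hbar,\dots,\pi_\hbar)\,,\qquad\nabla=\dd+A\,,\\
F&=\pm\sum_{n\ge1}\frac1{2\,n!}\,\cU_{n+2}(\xi,\xi,\pi_\hbar,\dots,\pi_\hbar)\,.
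\end{align*}
For fixed $s$, the product $\star$ is Kontsevich's star-product in the chart $z(s,\cdot)$. The $1$-form $A$ takes values in differential operators, and $F\in\cE^2$. Both $A$ and $F$ are divisible by $\hbar$.

\begin{prop}\label{prop-triple}
1) The product $\star$ is associative, $\nabla$ is a graded derivation of $(\cE^\bullet,\star)$, and, for the appropriate sign in $F$,
$$
\nabla^2=[F,\cdot\,]\,,\qquad\nabla F=0\,,
$$
where the bracket is the graded commutator for $\star$. \\
\indent 2) The triple $(\star,\nabla,F)$ does not change if $z$ is composed with an affine transformation depending on $s$. \\
\indent 3) The series $\star$ and $A$ are analytic of excess $0$ and $1$ respectively, and $F$ is analytic.
\end{prop}
The first two parts are those of \cite{CFT}, written for a general parameter space.
\begin{proof}
Terms containing $\xi$ three times or more have $m<0$ and vanish. By (K2), the image of $\xi+\pi_\hbar$ under $\cU$ is thus $(\star-B_0)+(\xi+A)\pm F$. It is a Maurer--Cartan element. The components of its equation in form degrees $0,1,2,3$ are the four assertions of 1).

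An affine change depending on $s$ transports $\pi_\hbar$ and $\xi$, and adds to $\xi$ a $1$-form with values in affine vector fields. So 2) follows from (K1) and (K3).

For 3) we work in the coordinates $(s,z)$. Locally the components of $\xi$ are bounded, and those of $\pi_l$ are at most $C^l(l-1)!$. Consider a term of order $\hbar^N$ that contains $j\in\{0,1,2\}$ copies of $\xi$ and the bivectors $\pi_{l_1},\dots,\pi_{l_n}$, with $\sum l_i=N$. Its order in each argument is at most $n+j\le N+j$, and $E=2n+j$. By Lemma \ref{lem-graph} its coefficients, multiplied by $\prod\alpha_i!$, are at most
$$
C^N\,\frac{(2n+j)!}{n!}\prod_i(l_i-1)!\ \le\ C^N\,n!\,(N-n)!\ \le\ C^NN!\,.
$$
There are fewer than $2^N$ sequences $(l_1,\dots,l_n)$ with sum $N$.
\end{proof}

\subsection{Flattenings}

\subsubsection{Definition}

\begin{dfn}
A \emph{flattening} is a form $\theta\in\hbar\cE^1$ such that
$$
F+\nabla\theta+\theta\star\theta=0\,.
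$$
A \emph{morphism} $\theta\to\theta'$ is an element $a\in\cE^0$ such that
$$
Da:=\nabla a+\theta'\star a-a\star\theta=0\,.
$$
\end{dfn}
Morphisms compose by $\star$, and the inverse of an invertible morphism is a morphism. Extend $D$ to $p$-forms by $Da=\nabla a+\theta'\star a-(-1)^pa\star\theta$. Then
$$
D^2a=[F,a]+(\nabla\theta'+\theta'\star\theta')\star a-a\star(\nabla\theta+\theta\star\theta)=0\,.
$$

\subsubsection{Formal solutions}\label{sec-formal}

Suppose that $(s,y)\mapsto(u(s,y),y)$ identifies $W$ with an open subset of a holomorphic vector bundle over an open set $V\subset X$, and that this subset is star-shaped about $0$ in every fibre. We will use two cases: $u=s-s_0$, and, when $S=X$, a coordinate $u$ centred at $s=y$.

Let $h$ be the radial homotopy in $u$. On $p$-forms with $p\ge1$ it is
$$
(h\omega)(u,y)=\int_0^1t^{p-1}\,\iota_u\big(\omega(tu,y)\big)\,dt\,,
$$
and it is zero on functions. Let $\ev$ be the restriction of functions to $u=0$, extended by zero to forms of positive degree. We regard functions on $V$ as functions on $W$. Then
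$$
\dd h+h\dd=\id-\ev\,,\qquad h^2=0\,,\qquad\ev\circ h=0\,.
$$

\begin{lem}\label{lem-formal}
1) The equation
\begin{equation}\label{eq-theta}
\theta=-h(F+A\theta+\theta\star\theta)
\end{equation}
has a unique solution in $\hbar\cE^1(W)$, and this solution is a flattening. \\
\indent 2) For any flattenings $\theta,\theta'$ on $W$, the map $\ev$ is a bijection from the morphisms $\theta\to\theta'$ onto $\cO(V)[[\hbar]]$. Its inverse is
\begin{equation}\label{eq-tau}
\tau=(\id+\Psi)^{-1}\,,\qquad\Psi a=h(Aa+\theta'\star a-a\star\theta)\,.
\end{equation}
\end{lem}
\begin{proof}
The right-hand side of \eqref{eq-theta} is an $\hbar$-adic contraction, so there is a unique solution. Put $R=F+\nabla\theta+\theta\star\theta$. Since $h\theta=0$ we have $hR=h\dd\theta-\theta=0$. Proposition \ref{prop-triple} gives $\nabla R+[\theta,R]=0$. Hence
$$
R=h\dd R=-h(AR+[\theta,R])\,.
$$
The operator on the right raises the order in $\hbar$, so $R=0$.

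Note that $\Psi=h(D-\dd)$ also raises the order in $\hbar$. If $Da=0$, then $a=\ev\,a+h\dd a=\ev\,a-\Psi a$, so $a=\tau(\ev\,a)$. Conversely let $a=\tau f$. Then $\ev\,a=f$ and $hDa=a-f+\Psi a=0$. As $D^2=0$, we get $Da=h\dd Da=-h(D-\dd)Da$, and so $Da=0$.
\end{proof}

\subsection{Estimates}\label{sec-est}

\subsubsection{The norms}

We keep the setting of \S\ref{sec-formal} and assume that $S$ is open in a vector space. Let $y$ be coordinates centred at a point of $V$, and trivialize the bundle in which $u$ takes its values near that point. Let $B$ be a bounded convex open neighbourhood of $0$ in the fibre such that
$$
K=\{u\in\bar B,\ y=0\}\subset W\,.
$$
Write $|u|$ for the gauge function of $B$, so that $B=\{|u|<1\}$. For $r>0$ put
$$
\rho=1-|u|-\frac{|y|}r\,,\qquad\Omega=\{\rho>0\}\,.
$$
The set $\Omega$ is a neighbourhood of $B\times\{0\}$. For small $r$ its closure is compact and lies in any given neighbourhood of $K$ in $W$. We fix such an $r$. All constants may depend on it.

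For a holomorphic function $f$ on $\Omega$ and an integer $m\ge0$, let $\|f\|_m=\sup\rho^m|f|$. For a form we add the norms of its coefficients in the basis given by the $ds^i$. Since $\rho\le1$, these norms decrease with $m$. Finally put
$$
N_\eps(f)=\sum_{n\ge0}\frac{\eps^n}{n!}\,\|f_n\|_{2n}\qquad\text{for }f=\sum\hbar^nf_n\,.
$$
If $N_\eps(f)<\infty$ for some $\eps>0$, then $f$ is analytic on $\Omega$. If $f$ is analytic near $\bar\Omega$, then $N_\eps(f)<\infty$ for small $\eps$. If in addition $f$ is divisible by $\hbar$, then $N_\eps(f)=O(\eps)$.

\subsubsection{The basic inequalities}

\begin{lem}\label{lem-est}
There is a constant $c$ such that for all small $\eps$ and all $f,g\in\cE^\bullet(\Omega)$,
\begin{enumerate}
\item[(a)] $N_\eps(f\star g)\le c\,N_\eps(f)N_\eps(g)$,
\item[(b)] $N_\eps(hf)\le c\,N_\eps(f)$,
\item[(c)] $N_\eps(hAf)\le c\,\eps\,N_\eps(f)$.
\end{enumerate}
\end{lem}
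\begin{proof}
\emph{Derivatives.} The function $\rho$ is Lipschitz near $\bar\Omega$. So there is $L\ge1$ with the following property: for $(s,y)\in\Omega$ and $0<\lambda<1$, the polydisc $\{s\}\times\{|y'-y|\le\lambda\rho(s,y)/L\}$ lies in $\Omega$, and on it $\rho\ge(1-\lambda)\rho(s,y)$. For $|\alpha|=p\ge1$, Cauchy's inequality gives
$$
\|\pa^\alpha f\|_{m+p}\le\alpha!\,L^p\lambda^{-p}(1-\lambda)^{-m}\|f\|_m\,.
$$
Take $\lambda=p/(m+p)$, or let $\lambda\to1$ if $m=0$. Then $(1-\lambda)^{-m}\le e^p$ and $\lambda^{-p}\le\binom{m+p}p$. Moreover $\binom{2a+q}q\le2^q\binom{a+q}q$, and this binomial coefficient increases with $q$. We conclude that
\begin{equation}\label{eq-nagumo}
\frac1{\alpha!}\,\|\pa^\alpha f\|_{2a+q}\le(2eL)^q\binom{a+q}q\|f\|_{2a}\qquad\text{whenever }|\alpha|\le q\,.
\end{equation}

\emph{Proof of (a).} Write $\star=\sum\hbar^nB_n$. We use \eqref{eq-coeff}, and \eqref{eq-nagumo} with $q=n$ in both arguments. For $f,g$ independent of $\hbar$ this gives
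\begin{align*}
\|B_n(f,g)\|_{2(a+b+n)}&\le C^{n+1}\,n!\binom{a+n}n\binom{b+n}n\|f\|_{2a}\|g\|_{2b}\\
&\le C^{n+1}(a+b+n)!\ \frac{\|f\|_{2a}}{a!}\,\frac{\|g\|_{2b}}{b!}\,,
\end{align*}
because $(a+n)!\,(b+n)!\le n!\,(a+b+n)!$. Multiply by $\eps^{a+b+n}/(a+b+n)!$ and sum. This proves (a) as soon as $C\eps\le1/2$.

\emph{Proof of (b).} The change of basis between the $ds^i$ and the $\dd u^i$ is bounded on $\bar\Omega$, and so is its inverse. The Euclidean length of $u$ is at most $C|u|$. Hence
$$
|h\omega|(u,y)\le C\,|u|\int_0^1|\omega|(tu,y)\,dt\,.
$$
Now $\rho(tu,y)=\rho(u,y)+(1-t)|u|$. This gives $\|h\omega\|_m\le C\|\omega\|_m$, which is (b). Integrating $\rho^{-m-1}$ in $t$, it also gives
\begin{equation}\label{eq-gain}
\|h\omega\|_m\le\frac Cm\,\|\omega\|_{m+1}\qquad(m\ge1)\,,
\end{equation}
with $C$ independent of $m$.

\emph{Proof of (c).} Write $A=\sum_{n\ge1}\hbar^nA_n$ and put $M=a+n\ge1$. We use \eqref{eq-nagumo} with $q=n+1$. Since $2a+n+1\le2M+1$, we obtain
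$$
\|A_nf\|_{2M+1}\le C^n\,n!\binom{a+n+1}{n+1}\|f\|_{2a}\le C^n(M+1)!\,\frac{\|f\|_{2a}}{a!}\,.
$$
The factor $M+1$ comes from the excess derivative. It is absorbed by \eqref{eq-gain} with $m=2M$:
$$
\frac{\|hA_nf\|_{2M}}{M!}\le C^n\,\frac{\|f\|_{2a}}{a!}\,.
$$
Therefore $N_\eps(hAf)\le\sum_{n\ge1}(C\eps)^n\,N_\eps(f)$.
\end{proof}

The proof of (a) used only that $\star$ is analytic of excess $0$. If $b$ is analytic near $\bar\Omega$, then $cN_\eps(\hbar b)<1$ for small $\eps$, so the geometric series for $(1+\hbar b)^{-1}$ has finite norm. Hence:

\begin{cor}\label{cor-ring}
Analytic symbols form a subalgebra for $\star$, and for every analytic star-product. An analytic symbol congruent to $1$ modulo $\hbar$ has an analytic inverse.
\end{cor}

\subsection{The analytic Poincar\'e lemma}

\begin{prop}\label{prop-poincare}
In the setting of \S\ref{sec-est} the following hold. \\
\indent 1) The flattening defined by \eqref{eq-theta} is analytic near $B\times\{0\}$. \\
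\indent 2) Let $\theta,\theta'$ be flattenings that are analytic near $K$. For all small $r$, and then all small $\eps$, one has $N_\eps(\tau f)\le2N_\eps(f)$ for every series $f$ on $\{|y|<r\}$. In particular, if $f$ is analytic near $y=0$, then $\tau f$ is analytic near $B\times\{0\}$.
\end{prop}
\begin{proof}
Let $\Phi(\theta)$ be the right-hand side of \eqref{eq-theta}. By Lemma \ref{lem-est},
$$
N_\eps(\Phi(\theta))\le c\,N_\eps(F)+c\,\eps\,N_\eps(\theta)+c^2N_\eps(\theta)^2\,.
$$
As $N_\eps(F)=O(\eps)$, the map $\Phi$ preserves the ball $N_\eps\le1/(2c^2)$ for small $\eps$. The iterates $\Phi^j(0)$ stay in this ball, and each of their coefficients is eventually that of the solution. So the solution lies in the ball as well.

In 2), choose $r$ so that $\theta$ and $\theta'$ are analytic near $\bar\Omega$. The operator $\Psi$ of \eqref{eq-tau} has norm at most $c\,\eps+c^2(N_\eps(\theta)+N_\eps(\theta'))=O(\eps)$. For small $\eps$ this is at most $1/2$.
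\end{proof}

The convex set $B$ is the same for all $f$, however small the domain of $f$ is. This is what makes the next statement hold at the level of sheaves.

\begin{cor}\label{cor-const}
Let $S_0$ be a convex open set of parameters. \\
\indent 1) If $S_0\times\{y_0\}\subset W$ and $S_1\Subset S_0$ is open and convex, there is an analytic flattening on $S_1\times V$ for some neighbourhood $V$ of $y_0$. \\
\indent 2) Let $\theta,\theta'$ be analytic flattenings on $S_0\times V$, and let $s_0\in S_0$. Then $\tau$, formed with $u=s-s_0$, identifies the inverse image of $\cG_V$ on $S_0\times V$ with the sheaf of analytic morphisms $\theta\to\theta'$. If $\theta=\theta'$, it is an isomorphism of algebras for the product $\star|_{s=s_0}$ on $\cG_V$.
\end{cor}
\begin{proof}
For 1), apply Proposition \ref{prop-poincare} to a convex open set lying between $\bar S_1$ and $S_0$.

For 2), apply it at each point of $V$ to convex sets exhausting $S_0$. We find that for every open $V'\subset V$ and every $s_1\in S_0$, restriction to $s=s_1$ is a bijection from the analytic morphisms on $S_0\times V'$ onto $\cG(V')$.

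Now take a germ of analytic morphism at $(s_1,y)$. Restrict it to $s=s_1$, and extend the result to $S_0\times V'$ for a small neighbourhood $V'$ of $y$. By the uniqueness in Lemma \ref{lem-formal}, this extension has the given germ, and it is the only one that does. So $\tau$ is bijective on stalks. It is multiplicative because $\star$ does not differentiate in $s$.
\end{proof}

\section{Applications to analytic quantization}

\subsection{Analytic weak quantizations}

\subsubsection{Definitions}

An \emph{analytic weak quantization} of a Poisson structure $\pi$ consists of an open cover $(U_i)$ of $X$ and of the following data:
\begin{itemize}
\item analytic star-products $\star_i$ on $U_i$ that quantize $\pi$;
\item isomorphisms $g_{ij}=\id+O(\hbar)$ from $\star_j$ to $\star_i$ on $U_{ij}$, which are series of differential operators and map $\cG$ onto itself;
\item analytic symbols $a_{ijk}=1+O(\hbar)$ on $U_{ijk}$.
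\end{itemize}
They are required to satisfy
\begin{equation}\label{eq-cocycle}
g_{ij}\,g_{jk}=\Ad(a_{ijk})\,g_{ik}\,,\qquad a_{ijk}\star_ia_{ikl}=g_{ij}(a_{jkl})\star_ia_{ijl}\,.
\end{equation}
Such data glue the algebras $(\cG_{U_i},\star_i)$ to a $\mathbf k$-linear \emph{algebroid stack}, that is, a linear stack which is locally non-empty and in which any two objects are locally isomorphic \cite{Ka,K2,KS}. If the growth conditions are forgotten, one obtains a weak quantization in the sense of \cite{CH}, up to the direction of the arrows.

\subsubsection{The two problems}

\begin{pb}\label{pb-weak}
Does every holomorphic Poisson structure have an analytic weak quantization?
\end{pb}

\begin{pb}\label{pb-actual}
Is every Poisson structure on a Stein manifold, or on a real analytic manifold, quantized by a global analytic star-product?
\end{pb}

\subsection{Existence of analytic weak quantizations}

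\subsubsection{A global family of charts}\label{sec-family}

In general $X$ has no holomorphic connection. We use a real analytic one and treat the conjugate variable as an additional parameter, as is done for canonical coordinates in K\"ahler geometry \cite{Kap}.

By Grauert's embedding theorem \cite{Gr}, every holomorphic vector bundle has a real analytic Hermitian metric. Its Chern connection is real analytic, with $(0,1)$-part $\bar\pa$. Choose any connection on $TX$ with these two properties.

Let $S$ be a small neighbourhood of the diagonal in $X\times\bar X$, and write $s(x)=(x,x)$. The Christoffel symbols extend holomorphically to $S$. Their transformation rule involves only holomorphic functions of the first variable, so it extends too. For each $w\in\bar X$ we thus have a holomorphic connection near the point $w$ of $X$.

For $s=(x,w)$ let $\zeta_s$ be the inverse of the exponential map at $x$ of this connection. It is a chart with values in $T_xX$, it vanishes at $x$, and its differential at $x$ is the identity. The map $(s,y)\mapsto\zeta_s(y)$ is holomorphic on a neighbourhood $W$ of the image of
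$$
i:X\longrightarrow S\times X\,,\qquad x\longmapsto(s(x),x)\,.
$$
A local frame of $TX$ turns $\zeta$ into a family of charts. By Proposition \ref{prop-triple} the triple $(\star,\nabla,F)$ does not depend on the frame, so it is defined on all of $W$.

For an open set $U\subset X$, consider the category whose objects are germs along $i(U)$ of analytic flattenings, and whose arrows are germs along $i(U)$ of analytic morphisms. By Corollary \ref{cor-ring} these categories form a $\mathbf k$-linear prestack. Let $\fA$ be the associated stack.

\subsubsection{The main theorem}

The answer to Problem \ref{pb-weak} is the case $\pi_\hbar=\hbar\pi$ of the following result.

\begin{thm}\label{thm-main}
Let $\pi_\hbar=\hbar\pi+O(\hbar^2)$ be an analytic formal Poisson structure on a complex manifold $X$. \\
\indent 1) The stack $\fA$ is the algebroid stack of an analytic weak quantization of $\pi$. The products $\star_i$ are Kontsevich's star-products of $\pi_\hbar$ in holomorphic charts. \\
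\indent 2) Up to equivalence, $\fA$ does not depend on the connection. On the domain of any holomorphic chart it is equivalent to the algebroid of the algebra $\cG$, equipped with Kontsevich's star-product in that chart.
\end{thm}
\begin{proof}
\emph{Local structure.} Let $x_0\in X$ and $s_0=s(x_0)$. By Corollary \ref{cor-const} there are a coordinate ball $S_0$ around $s_0$, a neighbourhood $V$ of $x_0$, and an analytic flattening $\theta$ on $S_0\times V$. Shrink $V$ so that $s(V)\subset S_0$. Then $\theta$ is an object over $V$.

Pull back the second part of that corollary along $i$. We find that $\tau$ identifies $(\cG_V,\star|_{s=s_0})$ with the sheaf of endomorphisms of $\theta$.

Any two objects defined near $x_0$ are defined on a product of this kind. The morphism $\tau(1)$ between them is congruent to $1$ modulo $\hbar$, so it is invertible by Corollary \ref{cor-ring}. Thus $\fA$ is an algebroid stack.

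\emph{Descent data.} Choose a locally finite cover by such sets $V_\lambda$, with objects $\theta_\lambda$, and a cover $(V'_\lambda)$ with $\overline{V'_\lambda}\subset V_\lambda$. For each $x$ choose an index $\lambda(x)$ and a neighbourhood $U_x\subset V'_{\lambda(x)}$ of $x$ with two properties. First, $U_x$ meets $V'_\lambda$ only if $x\in V_\lambda$. Second, the finitely many $\theta_\lambda$ with $x\in V_\lambda$ are defined on $U_x$, and are isomorphic there by morphisms congruent to $1$.

Rename this cover $(U_i)$. We now have objects $\theta_i$ on $U_i$, identifications $\tau_i$ of $(\cG,\star_i)$ with their endomorphisms, and isomorphisms $c_{ij}:\theta_j\to\theta_i$ on the whole of $U_{ij}$, with $c_{ij}=1+O(\hbar)$. Put
$$
g_{ij}=\tau_i^{-1}\circ\Ad(c_{ij})\circ\tau_j\,,\qquad a_{ijk}=\tau_i^{-1}\big(c_{ij}\star c_{jk}\star c_{ik}^{-1}\big)\,.
$$
The relations \eqref{eq-cocycle} follow by substitution. By construction $g_{ij}$ is an automorphism of the sheaf $\cG$, and $a_{ijk}$ is analytic.

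It remains to see that $g_{ij}$ is differential. Near a point $x\in U_{ij}$, let $T_if$ be the restriction of $\tau_if$ to $s=s(x)$. By \eqref{eq-tau}, and because $h$ is linear over functions of $y$, the map $T_i$ is a series of differential operators congruent to $\id$. Near $x$ we have $g_{ij}=T_i^{-1}\circ\Ad(c_{ij}|_{s=s(x)})\circ T_j$. This proves 1).

\emph{Independence.} Let $\zeta^0$ and $\zeta^1$ come from two connections. For $t\in\C$ the map $(1-t)\zeta^0_s+t\zeta^1_s$ still has differential the identity at $x$. So it gives a triple with parameter space $S\times\C$, defined near $i(X)\times[0,1]$. Form the prestack of germs along $i(U)\times[0,1]$ as before.

Apply Corollary \ref{cor-const} to the product of a small ball in $S$ and a convex neighbourhood of $[0,1]$. Its first part shows that this prestack is locally non-empty. Its second part shows that restriction to $t=0$, or to $t=1$, is bijective on sheaves of morphisms. Both restrictions therefore induce equivalences of the associated stacks.

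Finally, on the domain of a chart $z$ we may use the flat connection of $z$. Then $\zeta_s=z-z(x)$ is an affine transform of a family that does not depend on $s$. So $A=0$, $F=0$, and $\star$ is Kontsevich's product in the chart $z$. The form $\theta=0$ is a global object, and its endomorphisms are the sections of $\cG$.
\end{proof}

\begin{rmq}
If $\pi$ is symplectic and $\pi_\hbar=\hbar\pi$, apply 2) to Darboux charts. Then $\fA$ is locally the Moyal algebra of analytic symbols, which is the situation of \cite{PS}. We do not compare the two stacks globally.
\end{rmq}

\subsection{Existence of analytic star-products}

\subsubsection{Manifolds with a holomorphic connection}

\begin{thm}\label{thm-actual}
In the situation of Theorem \ref{thm-main}, assume that $TX$ has a holomorphic connection, which is the case if $X$ is Stein. Then there is an analytic star-product $*$ on $X$ that quantizes $\pi$, and $\fA$ is the algebroid of $(\cG_X,*)$.
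\end{thm}
\begin{proof}
On a Stein manifold a holomorphic connection exists by Cartan's Theorem B.

For a holomorphic connection the chart $\zeta_{(x,w)}$ does not depend on $w$. We may therefore take $S=X$, with $W$ a neighbourhood of the diagonal. By Corollary \ref{cor-const}, pulling back to $X\times\bar X$ does not change the sheaves of morphisms.

Put $u=\zeta_y(s)\in T_yX$, and shrink $W$ so that it is star-shaped in $u$. Now $h$ is defined globally, and $\ev$ is restriction to the diagonal. Equation \eqref{eq-theta} defines a global flattening $\theta$. By Proposition \ref{prop-poincare}, $\theta$ is analytic near the diagonal, and $\tau$ identifies $\cG_X$ with its sheaf of analytic endomorphisms. The product of endomorphisms becomes
$$
f*g=\ev(\tau f\star\tau g)\,.
$$
It is associative, has unit $1$, and quantizes $\pi$. We must check that it is analytic of excess $0$.

\emph{Order.} Let $I$ be the ideal of the diagonal, with $I^m=\cO$ for $m\le0$. Let $\cD_n$ be the space of operators $f\mapsto\sum_\alpha c_\alpha(s,y)\,\pa^\alpha f(y)$, where the sum is finite and $c_\alpha$ is a form with coefficients in $I^{|\alpha|-n}$.

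Composing with an operator of order $\le p$ in $y$ maps $\cD_n$ to $\cD_{n+p}$. The homotopy $h$ is linear over functions of $y$ and raises the $I$-adic order by one, so it maps $\cD_{n+1}$ to $\cD_n$. The coefficient of $\hbar^m$ in $A+[\theta,\cdot\,]$ has order at most $m+1$. By \eqref{eq-tau} and induction, the coefficient $\tau_n$ of $\hbar^n$ in $\tau$ lies in $\cD_n$.

An element of $\cD_n$ restricts to an operator of order $\le n$ on the diagonal. Hence $\ev\,B_m(\tau_af,\tau_bg)$ is bidifferential, of order at most $a+m$ in $f$ and $b+m$ in $g$. This is the order condition for $*$.

\emph{Growth.} Take $B$ so small that $\theta$ is analytic near $K$. Let $f,g$ be holomorphic and bounded on $\{|y|<r\}$. Proposition \ref{prop-poincare} and Lemma \ref{lem-est} give
$$
N_\eps(\tau f\star\tau g)\le4c\,\sup|f|\,\sup|g|\,.
$$
On the set $u=0$, $|y|\le r/2$ we have $\rho\ge1/2$. There the coefficient of $\hbar^n$ in $f*g$ is at most $4c\,(4/\eps)^nn!\,\sup|f|\,\sup|g|$. Taking monomials for $f$ and $g$ gives \eqref{eq-coeff}.
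\end{proof}

\subsubsection{Real analytic manifolds}

The next statement completes the answer to Problem \ref{pb-actual}.

\begin{cor}
Every real analytic Poisson manifold $M$ has a star-product with real coefficients that quantizes its bracket and extends to an analytic star-product on a complexification of $M$.
\end{cor}
\begin{proof}
Choose a real analytic connection on $M$ \cite{Gr}. The connection and the Poisson structure extend to a small complexification, to which Theorem \ref{thm-actual} applies. The weights $w_\Gamma$ are real and the solutions of \eqref{eq-theta} and \eqref{eq-tau} are unique. So the product commutes with complex conjugation.
\end{proof}

An analytic star-product can be evaluated at small values of $\hbar$ in the following sense.

\begin{cor}
Let $\sum\hbar^nB_n$ be an analytic star-product and let $V'\Subset V$ be open sets. There are $\eta,c,C>0$ with the following property. For $0<|\hbar|<1$, the product $f*_\hbar g=\sum_{n\le\eta/|\hbar|}\hbar^nB_n(f,g)$ satisfies
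$$
\sup_{V'}\big|(f_1*_\hbar f_2)*_\hbar f_3-f_1*_\hbar(f_2*_\hbar f_3)\big|\le C\,e^{-c/|\hbar|}\prod_i\sup_V|f_i|
$$
for all bounded holomorphic functions $f_1,f_2,f_3$ on $V$.
\end{cor}
\begin{proof}
Let $N=\lfloor\eta/|\hbar|\rfloor$. The terms of total order $\le N$ cancel by formal associativity. Each remaining term is a composite of $B_m$ and $B_n$ with $m,n\le N<m+n$. Applying \eqref{eq-sup} twice bounds it by $\prod\sup_V|f_i|$ times
$$
C^{m+n+2}\,m!\,n!\,|\hbar|^{m+n}\le C^2(C\eta)^{m+n}\,.
$$
Choose $\eta$ with $C\eta\le1/e$ and sum.
\end{proof}

\subsection{The homogeneous case}

Let $X\to Y$ be a holomorphic principal $\C^\times$-bundle, and let $\pi$ be a Poisson structure on $X$ whose bracket lowers the degree of homogeneity by one. This is the same as a Jacobi structure on $Y$. When $\pi$ is symplectic, $Y$ is a contact manifold.

Let $\cG^{\rm hom}_Y$ be the sheaf on $Y$ of analytic symbols $\sum\hbar^nf_n$ on $X$ such that $f_n$ is homogeneous of degree $-n$. In the contact case these are the total symbols of microdifferential operators of order $\le0$, and an algebroid stack of such operators was constructed in \cite{Ka}.

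\begin{thm}\label{thm-jacobi}
Every complex Jacobi manifold $Y$ carries a $\C$-linear algebroid stack that is locally the algebroid of $\cG^{\rm hom}_Y$, equipped with Kontsevich's star-product of $\hbar\pi$ in coordinates $(z,\log t)$. Here $z$ is a chart of $Y$ and $t$ is a fibre coordinate.
\end{thm}
\begin{proof}
Choose real analytic connections on $TY$ and on the bundle $X$ as in \S\ref{sec-family}, and let $S$ be a neighbourhood of the diagonal in $Y\times\bar Y$. Each $s\in S$ gives a chart $\zeta_s$ of $Y$. Parallel transport along the rays of this chart gives a fibre coordinate $t_s$, unique up to a factor depending only on $s$.

The charts $(\zeta_s,\log t_s)$ are thus defined up to affine transformations depending on $s$. They determine a triple $(\star,\nabla,F)$ on the preimage in $S\times X$ of a neighbourhood of $i(Y)$.

The group $\C^\times$ acts on these charts by translations. Give $\hbar$ degree one, so that $\hbar\pi$ is invariant. By (K1) the triple is invariant. The homotopy $h$ for $u=s-s_0$ commutes with the action. Hence \eqref{eq-theta} has an invariant solution, and $\tau$ preserves invariance when $\theta$ and $\theta'$ are invariant.

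An invariant series that is analytic near one point of an orbit is analytic near the whole orbit. So Corollary \ref{cor-const} holds for invariant flattenings and invariant morphisms, with $\cG^{\rm hom}_Y$ in place of $\cG$. Form the prestack of their germs along the preimage of $i(Y)$. The first step of the proof of Theorem \ref{thm-main} shows that its associated stack has the stated local form.
\end{proof}

\subsection{Optimality}

The factor $n!$ is forced by associativity as soon as the bracket is non-zero.

\begin{prop}\label{prop-sharp}
Let $\sum\hbar^nB_n$ be a star-product quantizing $\pi$, where $B_n=\sum b^n_{\alpha\beta}\,\pa^\alpha\otimes\pa^\beta$ has order at most $n$ in each argument. Suppose that $\pi(y)\ne0$ and that $|b^n_{\alpha\beta}(y)|\le C^{n+1}(n!)^\kappa/(\alpha!\,\beta!)$ for all $n,\alpha,\beta$. Then $\kappa\ge1$.
\end{prop}
\begin{proof}
Put $\sigma_n(p,q)=\sum_{|\alpha|=|\beta|=n}b^n_{\alpha\beta}(y)\,p^\alpha q^\beta$ and $\sigma=\sum\hbar^n\sigma_n$. The part of highest total order in the associativity equation is
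$$
\sigma(p,q)\,\sigma(p+q,r)=\sigma(q,r)\,\sigma(p,q+r)\,.
$$
Since $\sigma_1$ is bilinear, $\exp(\hbar\sigma_1)$ satisfies the same equation.

Suppose that the two solutions agree below order $n\ge2$, and let $\delta=\sigma_n-\sigma_1^n/n!$. Then
$$
\delta(p,q)+\delta(p+q,r)=\delta(q,r)+\delta(p,q+r)\,.
$$
The part of degree $n$ in $r$ says that $\delta$ is additive in its first variable. It is also homogeneous of degree $n\ge2$ in that variable, so $\delta=0$. Thus $\sigma_n=\sigma_1^n/n!$ for all $n$.

The skew part of $\sigma_1$ is non-zero because $\pi(y)\ne0$. Choose $p,q$ of norm at most $1$ with $\sigma_1(p,q)\neq0$. Since $\sum_{|\alpha|=n}1/\alpha!=d^n/n!$, we get
$$
\frac{|\sigma_1(p,q)|^n}{n!}\le C^{n+1}d^{2n}(n!)^{\kappa-2}
$$
for all $n$. This requires $\kappa\ge1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS}
M.~Andler, A.~Dvorsky, and S.~Sahi,
Kontsevich quantization and invariant distributions on Lie groups,
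Ann. Sci. \'Ecole Norm. Sup. (4) {\bf35} (2002), 371--390.

\bibitem{BK}
L.~Boutet de Monvel and P.~Kr\'ee,
Pseudo-differential operators and Gevrey classes,
Ann. Inst. Fourier {\bf17} (1967), 295--323.

\bibitem{BGNT}
P.~Bressler, A.~Gorokhovsky, R.~Nest, and B.~Tsygan,
Deformation quantization of gerbes,
Adv. Math. {\bf214} (2007), 230--266.

\bibitem{CH}
D.~Calaque and G.~Halbout,
Weak quantization of Poisson structures,
J. Geom. Phys. {\bf61} (2011), 1401--1414.

\bibitem{CVdB}
D.~Calaque and M.~Van den Bergh,
Hochschild cohomology and Atiyah classes,
Adv. Math. {\bf224} (2010), 1839--1889.

\bibitem{CDF}
A.~S.~Cattaneo, B.~Dherin, and G.~Felder,
Formal symplectic groupoid,
Comm. Math. Phys. {\bf253} (2005), 645--674.

\bibitem{CFT}
A.~S.~Cattaneo, G.~Felder, and L.~Tomassini,
From local to global deformation quantization of Poisson manifolds,
Duke Math. J. {\bf115} (2002), 329--352.

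\bibitem{Ch}
L.~Charles,
Analytic Berezin--Toeplitz operators,
Math. Z. {\bf299} (2021), 1015--1035.

\bibitem{De}
A.~Deleporte,
Toeplitz operators with analytic symbols,
J. Geom. Anal. {\bf31} (2021), 3915--3967.

\bibitem{Fe}
B.~Fedosov,
A simple geometrical construction of deformation quantization,
J. Differential Geom. {\bf40} (1994), 213--238.

\bibitem{Gr}
H.~Grauert,
On Levi's problem and the imbedding of real-analytic manifolds,
Ann. of Math. (2) {\bf68} (1958), 460--472.

\bibitem{GR}
S.~Gutt and J.~Rawnsley,
Natural star products on symplectic manifolds and quantum moment maps,
Lett. Math. Phys. {\bf66} (2003), 123--139.

\bibitem{Kap}
M.~Kapranov,
Rozansky--Witten invariants via Atiyah classes,
Compositio Math. {\bf115} (1999), 71--113.

\bibitem{Ka}
M.~Kashiwara,
Quantization of contact manifolds,
Publ. Res. Inst. Math. Sci. {\bf32} (1996), 1--7.

\bibitem{KS}
M.~Kashiwara and P.~Schapira,
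{\it Deformation quantization modules},
Ast\'erisque {\bf345} (2012).

\bibitem{K1}
M.~Kontsevich,
Deformation quantization of Poisson manifolds,
Lett. Math. Phys. {\bf66} (2003), 157--216.

\bibitem{K2}
M.~Kontsevich,
Deformation quantization of algebraic varieties,
Lett. Math. Phys. {\bf56} (2001), 271--294.

\bibitem{Na}
M.~Nagumo,
\"Uber das Anfangswertproblem partieller Differentialgleichungen,
Japan. J. Math. {\bf18} (1942), 41--47.

\bibitem{PS}
P.~Polesello and P.~Schapira,
Stacks of quantization-deformation modules on complex symplectic manifolds,
Int. Math. Res. Not. (2004), no. 49, 2637--2664.

\bibitem{RSV}
O.~Rouby, J.~Sj\"ostrand, and S.~V\~u Ng\d{o}c,
Analytic Bergman operators in the semiclassical limit,
Duke Math. J. {\bf169} (2020), 3033--3097.

\bibitem{SKK}
M.~Sato, T.~Kawai, and M.~Kashiwara,
Microfunctions and pseudo-differential equations,
in Lecture Notes in Math. {\bf287}, Springer, 1973, 265--529.

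\bibitem{Sj}
J.~Sj\"ostrand,
Singularit\'es analytiques microlocales,
Ast\'erisque {\bf95} (1982), 1--166.

\bibitem{Wa}
S.~Waldmann,
Convergence of star products: from examples to a general framework,
EMS Surv. Math. Sci. {\bf6} (2019), 1--31.

\bibitem{Ye}
A.~Yekutieli,
Twisted deformation quantization of algebraic varieties,
Adv. Math. {\bf268} (2015), 241--305.

\end{thebibliography}
\end{document}
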